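\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Rbar}{\overline{\mathbb R}}
\newcommand{\BB}{\mathbb B}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\lx}{[x^{\pm 1}]}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Stab}{Stab}

\begin{document}

\title{Frobenius and the Realizability of Tropical Ideals}
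\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that one additional axiom for tropical ideals, closure under the
Frobenius map, detects realizability in characteristic $p$. A subset of $\RR^n$
is the tropicalization of a variety over a trivially valued field of
characteristic $p$ if and only if it is the variety of a Frobenius-closed
tropical ideal with Boolean coefficients. For arbitrary real valuations, a
tropical ideal comes from an irreducible variety over an algebraically closed
field of characteristic $p$ if and only if it is Frobenius-closed and satisfies
a maximality condition. The field, its valuation and the variety are
constructed from the tropical ideal. As consequences we characterize
combinatorially the algebraic matroids of characteristic $p$, and the Boolean
tropical ideals of irreducible varieties in characteristic zero.
\end{abstract}

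\maketitle

\section{Introduction}

A basic problem of tropical geometry is to recognize which tropical objects
come from algebraic varieties. For polyhedral complexes the balancing condition
is necessary but far from sufficient. There are subtle obstructions already for
curves of prescribed genus \cite{Speyer}, and there are balanced fans that are
not the support of any tropicalization \cite{Yu}.

Tropical scheme theory \cite{GG} supplies more structure with which to attack
this problem. Maclagan and Rinc\'on \cite{MR} isolated the class of
\emph{tropical ideals}, whose elements supported on any finite set of monomials
form the vectors of a valuated matroid. They proved that these ideals have
polyhedral varieties and satisfy the ascending chain condition, and later that
the top-dimensional parts of the varieties are balanced \cite{MR2}. The
matroid axiom excludes some tropical linear spaces
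\cite{DR, Anderson, Nakajima}, but it does not imply realizability:
non-realizable tropical ideals appear in \cite[Example 2.8]{MR} and in
\cite{AR, FGGM}. This leaves the question of what has to be added to the
matroid axiom to recover algebraic geometry.

We answer this question in positive characteristic. Let
$\Rbar=(\RR\cup\{\infty\},\min,+)$ be the tropical semiring and
$\BB=\{0,\infty\}$ its Boolean subsemiring. We work in the torus, and write
$\Rbar\lx$ and $\BB\lx$ for the semirings of Laurent polynomials in $n$
variables. The variety $V(I)$ of an ideal $I$ is the set of $w\in\RR^n$ at
which every $f\neq\infty$ in $I$ attains its minimum at least twice.

\begin{definition}\label{d:closed}
For an integer $m\geq2$ and a tropical polynomial
$f=\bigoplus a_u\odot x^u$, put $f^{[m]}:=\bigoplus (ma_u)\odot x^{mu}$. A
tropical ideal $I$ is \emph{$m$-closed} if it satisfies the following
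``Frobenius axiom'':
\begin{itemize}
\item If $f\in I$ then $f^{[m]}\in I$.
\end{itemize}
\end{definition}

The axiom looks mild, since $f^{[m]}$ defines the same function as the tropical
power $f^m$, which lies in $I$ in any case. In characteristic $p$ we have
$\trop(g^p)=\trop(g)^{[p]}$, so all tropicalizations are $p$-closed. Our first
main result is a converse.

\begin{theorem}\label{t:introvarieties}
Let $p$ be a prime. A subset of $\RR^n$ is the tropicalization of a closed
subvariety of the torus over a trivially valued field of characteristic $p$ if
and only if it is the variety of a $p$-closed tropical ideal in $\BB\lx$.
\end{theorem}

There is no hypothesis on dimension, purity or smoothness. Our second main
result realizes the ideal itself, and allows nontrivial valuations. Let
$\varphi(I)\subseteq\BB\lx$ be obtained from $I$ by replacing all finite
coefficients by $0$. We call $I$ \emph{$p$-irreducible} if it is $p$-closed,
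$V(\varphi(I))$ is nonempty, and every $p$-closed tropical ideal in $\BB\lx$
strictly containing $\varphi(I)$ has a variety of smaller dimension than
$V(\varphi(I))$.

\begin{theorem}\label{t:introideals}
(Realizability of tropical ideals.)
A tropical ideal $I\subseteq\Rbar\lx$ is the tropicalization of a prime ideal
over an algebraically closed valued field of characteristic $p$ if and only if
$I$ is $p$-irreducible.
\end{theorem}

In particular, a polyhedral complex is the tropicalization of an irreducible
variety over such a field exactly when it is the variety of a $p$-irreducible
tropical ideal. Within the class of $p$-closed ideals, this also provides the
notion of irreducibility and the full Structure Theorem asked for in
\cite[Remark 5.13]{MR}.

Definition~\ref{d:closed} mentions neither fields nor primes, but it singles
out the prime powers.

\begin{theorem}\label{t:introcomposite}
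If $m$ is not a prime power, then the variety of any $m$-closed tropical ideal
in $\BB\lx$ is a finite union of rational linear subspaces.
\end{theorem}

We give two applications. The first is to characteristic zero, where the
Boolean tropical ideals of irreducible varieties turn out to be exactly the
limits of $p$-irreducible ideals as $p\to\infty$ (Corollary~\ref{c:zero}). The
second is a characterization of the algebraic matroids of characteristic $p$
that makes no reference to a field (Corollary~\ref{c:algebraic}). The Frobenius
map was used by Bollen, Draisma and Pendavingh \cite{BDP} to attach a valuation
to an algebraic matroid, which gives a necessary condition for algebraicity.
Our condition is also sufficient. It involves an infinite matroid and is not an
algorithm; Boege and Yashfe \cite{BY} have shown that no algorithm exists.

The proofs have three steps. We first enlarge a $p$-closed ideal so that its
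matroid, viewed at two very different scales, becomes a tensor product. The
relevance of matroid tensor products to tropical ideals was discovered by
Draisma and Rinc\'on \cite{DR}. Next we use this product to represent the
valuated matroid over a valued division ring. This step is a valuated version
of a theorem of B\'erczi, Geh\'er, Imolay, Lov\'asz, Padr\'o and Schwarcz
\cite[Theorem 1.1]{BGILPS}, and follows their strategy. Finally we show that
dilated circuits define commuting linear operators on the representation. These
operators generate the coordinate ring we are looking for. Relations that
persist under dilation have also been studied for actual fields, in connection
with mixing of $\ZZ^n$-actions; see \cite{Masser}.

Section~\ref{s:closed} contains background, examples, and two facts about
varieties in characteristic $p$. The first step is carried out in
Section~\ref{s:product}, and the other two in Section~\ref{s:coordinates}. In
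Section~\ref{s:realizability} we deduce Theorems~\ref{t:introvarieties}
and~\ref{t:introcomposite} (Theorem~\ref{t:varieties}),
Theorem~\ref{t:introideals} (Theorem~\ref{t:ideals}), and the applications.

\section{Frobenius-closed tropical ideals}\label{s:closed}

In this section we restate the Frobenius axiom in terms of matroids, and look
at the tropical ideals that arise in characteristic $p$. We use \cite{Oxley}
for matroids and \cite{MS} for tropicalizations.

\subsection{Invariant matroids}

All matroids are finitary, meaning that their circuits are finite. We write
$r_M$ and $\cl_M$ for rank and closure. A \emph{cycle} is a finite union of
circuits. Sets $A_1,\dots,A_k$ are \emph{skew} if
$r(\bigcup A_i')=\sum r(A_i')$ for all finite $A_i'\subseteq A_i$. We write
$M\preceq N$ if $N$ is a quotient of $M$. This means that every circuit of $M$
is a cycle of $N$, or equivalently that $\cl_M(S)\subseteq\cl_N(S)$ for all
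$S$. If $M\preceq N$ and both have the same finite rank then $M=N$
\cite[\S7.3]{Oxley}.

A valuated matroid on $E$ is given by its \emph{vectors}, which are finitely
supported elements of $\Rbar^E$. They form a semimodule and satisfy the
\emph{elimination axiom}: if $\alpha_e=\beta_e\neq\infty$, there is a vector
$\gamma\geq\min(\alpha,\beta)$ with $\gamma_e=\infty$, and with equality in all
coordinates where $\alpha$ and $\beta$ differ. The supports of the vectors are
the cycles of the underlying matroid. Each circuit supports a vector that is
unique up to an additive constant, called its \emph{valuated circuit}, and
these generate all vectors. Restriction to a subset keeps the vectors supported
there, and contraction forgets coordinates. See \cite[\S\S2--3]{MR}.

Identifying monomials with their exponents, a tropical ideal $I$ is a valuated
matroid on $\ZZ^n$ that is invariant under translation. We call a
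translation-invariant matroid on a lattice an \emph{invariant matroid}.
Tropical ideals in $\BB\lx$ are the same as invariant matroids on $\ZZ^n$
\cite[Theorem 2.9]{AR}, inclusion corresponds to $\preceq$, and $\varphi(I)$
corresponds to the underlying matroid of $I$. Thus an invariant matroid $M$ is
$m$-closed if and only if $mC=\{mu:u\in C\}$ is a cycle for every circuit $C$.
Its variety is
\[
V(M)=\{w\in\RR^n:\textstyle\min_{u\in C}w\cdot u
\text{ is attained at least twice for every circuit }C\}.
\]
If $M\preceq N$ then $V(N)\subseteq V(M)$, and if $V(M)\ne\emptyset$ then $M$
has no loops. We need two results of Maclagan and Rinc\'on.
\begin{itemize}
\item Invariant matroids on $\ZZ^n$ satisfy the ascending chain condition for
$\preceq$ \cite[Theorems 1.3 and 3.11]{MR}.
\item Finitely many circuits suffice in the definition of $V(M)$
\cite[Theorem 5.9]{MR}. In particular $V(M)$ is the support of a finite
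rational fan.
\end{itemize}

The next lemma is the usual Gr\"obner basis argument.

\begin{lemma}\label{l:generation}
Every invariant matroid $N$ on a lattice $L$ has a finite set $\mathcal G$ of
circuits with the following property. Let $D$ be a division ring, and let $W$
be a left subspace of $\bigoplus_L D$ all of whose elements have cycles of $N$
as supports. Suppose that for each translate of a member of $\mathcal G$ we are
given an element of $W$ with that support. Then these elements span $W$, and
the minimal nonempty supports in $W$ are the circuits of $N$.
\end{lemma}

\begin{proof}
Identify $L$ with $\ZZ^l$, and fix a term order on $\NN^l$ refining the degree.
Call $u\in\NN^l$ \emph{standard} if it is not the largest element of a circuit
in $\NN^l$. The standard elements are independent, and the other elements are
stable under adding $\NN^l$. By Dickson's lemma the latter are generated by the
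largest elements of a finite set $\mathcal G$ of circuits in $\NN^l$.

Division by the given elements reduces any vector supported in $\NN^l$ to one
supported on standard elements, without raising the degree. For a vector in $W$
the remainder is zero, because its support is an independent cycle. Let $N'$ be
the matroid whose circuits are the minimal nonempty supports in $W$, so that
$N'\preceq N$. On the elements of degree at most $e$, the rank of $N'$ is at
most the number of standard elements, which is at most the rank of $N$. Hence
$N'$ and $N$ agree there. Any finite set lies in a translate of $\NN^l$, where
the same arguments apply.
\end{proof}

For an ideal $\fa\subseteq k\lx$ over a field, let $M(\fa)$ be the matroid of
the monomials in the vector space $k\lx/\fa$. It underlies $\trop(\fa)$, and is
unchanged by extending $k$. If $k$ is infinite, its cycles are the supports of
the elements of $\fa$. From now on an \emph{irreducible variety} is an
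irreducible closed subvariety $X$ of the torus over an algebraically closed
field. We write $M(X)$ for the matroid of its ideal, and $\trop(X)=V(M(X))$ for
its tropicalization with respect to the trivial valuation. This is the support
of a balanced rational fan of pure dimension $\dim X$ \cite[Theorem 3.3.5]{MS}.

\begin{example}(\emph{Two tropical lines.})
The non-realizable line of \cite[Example 2.8]{MR} contains $0\oplus x\oplus y$,
but $0\oplus x^m\oplus y^m$ has independent support for every $m\geq2$. It is
therefore not $m$-closed for any $m$. It has the same variety as the $p$-closed
ideal obtained by tropicalizing $\langle 1+x+y\rangle$ over $\mathbb F_p$.
\end{example}

\begin{example}(\emph{The maximality condition is needed.})
Let $M$ be the rank-two matroid on $\ZZ^2$ whose parallel classes are the
cosets of $4\ZZ^2$; compare \cite{AR}. It is $p$-closed for every odd prime
$p$. Suppose that $M=M(\fa)$ over an algebraically closed field $k$, and put
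$A=k\lx/\fa$. Then $(\ZZ/4)^2$ embeds in $A^*/k^*$. Since $\dim_kA=2$, this
group is isomorphic to $k^*$ or to $(k,+)$, which is a contradiction. So a
$p$-closed ideal need not be realizable, even though here its variety $\{0\}$
is.
\end{example}

\subsection{Varieties in characteristic $p$}

For $P,S\subseteq\ZZ^n$ we write $P+qS=\{a+qs:a\in P,\ s\in S\}$.

\begin{lemma}\label{l:classical}
Let $X$ be an irreducible variety over a field $k$ of characteristic $p$, with
function field $K$, and let $r$ be the rank function of $M(X)$. Fix finite sets
$P,S\subseteq\ZZ^n$. Then $r(qS)=r(S)$ for every power $q$ of $p$. For all
large powers $q$, the monomials in $P$ span a space of dimension $r(P)$ over
$K^q$, and
\[ r(P+qS)=r(P)\,r(S). \]
\end{lemma}

\begin{proof}
The first claim holds because $g\mapsto g^q$ is an isomorphism $K\to K^q$
taking $k$ onto $k$. For the rest we may assume that $P$ is independent. Let
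$W_q\subseteq K^P$ be the $K$-span of the $K^q$-linear relations among the
monomials in $P$. These spaces decrease with $q$, so they stabilize. The
reduced row echelon basis of the stable space has entries in
$\bigcap_qK^q=k$, so that space is zero. Finally, products of $k$-independent
elements of $K^q$ with $K^q$-independent elements of $K$ are $k$-independent.
\end{proof}

\begin{lemma}\label{l:maximal}
Let $X$ and $Y$ be irreducible varieties of the same dimension $d$ over fields
of characteristic $p$. If $M(X)\preceq M(Y)$ then $M(X)=M(Y)$.
\end{lemma}

\begin{proof}
Let $M_q(X)$ be the matroid of the monomials in $K$ over $K^q$. The monomials
span $K$ over $K^q$, so its rank is $[K:K^q]=q^d$. Let
$\Delta_e=\{u\in\NN^n:|u|\leq e\}$. For $a\in\ZZ^n$ and a finite set $P$, let
$\rho(e)$ be the rank of $a+q\Delta_e$ in $M(X)$ after contracting $P+q\ZZ^n$.

If $a$ is not in the closure of $P$ in $M_q(X)$, then $\rho(e)=r(\Delta_e)$,
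which grows like a positive multiple of $e^d$. Otherwise $h^qx^a$ lies in the
$k$-span of the monomials in $P+q\ZZ^n$ for some nonzero $h\in k[X]$. Then
$\rho(e)$ is at most the dimension of the span of $\Delta_e$ in
$k[X]/\langle h\rangle$, which is $o(e^d)$. The same holds for $Y$. Ranks of
contractions can only drop in a quotient, so $M_q(X)\preceq M_q(Y)$. Both have
rank $q^d$, and hence they are equal.

By Lemma~\ref{l:classical}, a finite independent set of $M(X)$ is independent
in $M_q(X)=M_q(Y)$ for large $q$, and thus in $M(Y)$. Independent sets of a
quotient are always independent in the original matroid, so $M(X)=M(Y)$.
\end{proof}

\section{The product rule for tropical ideals}\label{s:product}

In this section we recover the product formula of Lemma~\ref{l:classical} from
the Frobenius axiom alone, after passing to a suitable larger ideal.

Fix $m\geq2$ and let $Q=\{m,m^2,m^3,\dots\}$. By the Ellis--Numakura theorem
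\cite[Theorem 2.5]{HS}, the multiplicative semigroup $Q$ has an
\emph{idempotent ultrafilter} $\omega$. We say that a statement holds for
\emph{almost all} $q$ if it holds on a set in $\omega$. Idempotence means that
a statement $\Phi(q)$ holds for almost all $q$ if and only if
\begin{equation}\label{eq:idempotent}
\text{for almost all } q', \text{ the statement } \Phi(q'q)
\text{ holds for almost all } q .
\end{equation}
Since $Q$ has no idempotent element, $\omega$ is not principal.

\begin{definition}(\emph{The product rule.})
A pair $(N,J)$ of loopless invariant matroids on $\ZZ^n$ satisfies the
\emph{product rule} if for all finite $P,S\subseteq\ZZ^n$ we have
\[ r_N(P+qS)=r_N(P)\,r_J(S)\qquad\text{for almost all } q. \]
\end{definition}

Taking $P=\{0\}$ shows that a finite set $C$ is then a circuit of $J$ if and
only if $qC$ is a circuit of $N$ for almost all $q$. The same holds for cycles.

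We need the following lemma. Its proof adapts the finite generation criterion
of Bieri and Strebel \cite{BS} from modules to matroids.

\begin{lemma}\label{l:rows}
Let $H$ be a matroid on $\ZZ^n\times\{s,t\}$ that is invariant under
translation of the first factor, and write $R_s=\ZZ^n\times\{s\}$ and
$R_t=\ZZ^n\times\{t\}$. If $w\notin V(H|R_s)$ and $w\notin V(H/R_s)$, then
$w\notin V(H|R_t)$.
\end{lemma}

\begin{proof}
By assumption there is a finite set $A\subseteq\ZZ^n$, with $w\cdot a>0$ for
all $a\in A$, such that
\begin{equation}\label{eq:push}
(0,s)\in\cl(A\times\{s\})\qquad\text{and}\qquad
(0,t)\in\cl\bigl((A\times\{t\})\cup R_s\bigr).
\end{equation}
If $A$ is empty then all elements are loops and we are done. Otherwise, choose
a full-dimensional rational cone containing $w$ whose nonzero elements are
positive on $A$. After subdividing we may assume that it is unimodular. The
lattice points of the dual cone form a monoid $\Pi\cong\NN^n$ on which $w$ is
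nonnegative, and every element of $A$ has positive coordinates in the basis of
$\Pi$. Adding enough elements of $A$ to any lattice point therefore moves it
into $\Pi$. Iterating \eqref{eq:push}, we see that $E=\Pi\times\{s,t\}$ spans
$H$.

Fix $a\in A$, and consider the increasing sets $Y_j=(\Pi-ja)\times\{t\}$.
Well-order $E$ by a term order on $\Pi$, breaking ties by $s<t$. Let $B_j$ be
the set of elements of $E$ that are not in the closure of $Y_j$ together with
their predecessors. Then $B_j$ is a basis of $H/Y_j$. The sets $E\setminus B_j$
increase with $j$ and are stable under translation by $\Pi$. By Dickson's
lemma, $B_j=B_{j+1}$ for some $j$.

Any $y\in Y_{j+1}$ lies in $\cl(Y_j\cup B_j)$, and $B_j$ is independent in
$H/Y_{j+1}$. The exchange property gives $y\in\cl(Y_j)$. In particular
$(-(j+1)a,t)$ lies in the closure of elements of $R_t$ of strictly larger
$w$-weight, so $w\notin V(H|R_t)$.
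\end{proof}

\begin{theorem}\label{t:product}
(The product rule holds in a quotient.)
Let $M$ be an $m$-closed invariant matroid, and fix $w\in V(M)$. There are
invariant matroids $M\preceq J\preceq N$ with $w\in V(N)$ such that $(N,J)$
satisfies the product rule.
\end{theorem}

\begin{proof}
Let $\mathcal P$ be the set of invariant matroids $N'$ with $M\preceq N'$ and
$w\in V(N')$. For an invariant matroid $N'$, let $\omega N'$ be the invariant
matroid in which the rank of a finite set $S$ is the value taken by
$r_{N'}(qS)$ for almost all $q$. This operation preserves $\preceq$, and
$\omega(\omega N')=\omega N'$ by \eqref{eq:idempotent}. It also maps
$\mathcal P$ to itself. Indeed, if $N'\in\mathcal P$ and $C$ is a circuit of
$M$, then $qC$ is a cycle of $M$ and hence of $N'$ for all $q\in Q$. Moreover,
every circuit of $\omega N'$ has a dilate that is a circuit of $N'$, so
$w\in V(\omega N')$.

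The elements of $\mathcal P$ fixed by $\omega$ include $\omega M$. By the
ascending chain condition we can choose a maximal one $J$, and then a maximal
element $N$ of $\mathcal P$ with $J\preceq N$. The choice of $J$ gives
\begin{equation}\label{eq:return}
\omega N'=J\qquad\text{for all } N'\in\mathcal P \text{ with } J\preceq N'.
\end{equation}

Define a matroid $\widetilde N$ on $\ZZ^n\times\ZZ^n$ by giving a finite set
$F$ the rank that $\{a+qs:(a,s)\in F\}$ has in $N$ for almost all $q$. It is
invariant under translation in both factors. Each row $R_s=\ZZ^n\times\{s\}$
carries a copy of $N$, and each column $\{a\}\times\ZZ^n$ carries a copy of
$\omega N=J$. We must show that the rows indexed by an independent set of $J$
are skew.

For a finite set $S$ and $s\notin S$, put $R_S=\bigcup_{s'\in S}R_{s'}$ and
$N(s|S)=(\widetilde N/R_S)|R_s$. This is an invariant matroid on $\ZZ^n$ with
$N\preceq N(s|S)$. Since $N$ is maximal in $\mathcal P$,
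\begin{equation}\label{eq:dichotomy}
w\in V(N(s|S))\iff N(s|S)=N\iff R_s \text{ and } R_S \text{ are skew}.
\end{equation}
Say that $s$ \emph{depends on} $S$ if $s\in S$ or $w\notin V(N(s|S))$. This
property is preserved by enlarging $S$. We check the two remaining axioms for
the dependence relation of a matroid; in both we may assume that $s$ and $t$
are distinct and not in $S$. If $s$ depends on $S$ and $t$ depends on
$S\cup\{s\}$, then $t$ depends on $S$, by Lemma~\ref{l:rows} applied to
$(\widetilde N/R_S)|(R_s\cup R_t)$. If $t$ depends on $S\cup\{s\}$ but not on
$S$, then $s$ depends on $S\cup\{t\}$. Otherwise \eqref{eq:dichotomy} would
make $R_S$, $R_t$ and $R_s$ skew, and $t$ would not depend on $S\cup\{s\}$.

We obtain an invariant matroid $\Lambda$ on $\ZZ^n$. By \eqref{eq:dichotomy}, a
finite set is independent in $\Lambda$ exactly when its rows are skew. If
$s\in\cl_J(S)\setminus S$ then all elements of $N(s|S)$ are loops, so
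$J\preceq\Lambda$.

We claim that $w\in V(\Lambda)$. If not, some $s$ depends on a set $S$ with
$w\cdot s'>w\cdot s$ for all $s'\in S$. Then $(0,s)$ lies in the closure of
finitely many elements $(a,s')$, each of which has either $s'\in S$, or $s'=s$
and $w\cdot a>0$. For almost all $q$, the element $qs$ lies in the closure in
$N$ of the elements $a+qs'$, and all of these have strictly larger $w$-weight.
This contradicts $w\in V(N)$. Hence $\Lambda\in\mathcal P$, and
$\omega\Lambda=J$ by \eqref{eq:return}.

Now let $S$ be a finite dependent set of $\Lambda$. There is a finite set $P$
with $r_N(P+qS)<|S|\,r_N(P)$ for almost all $q$. By \eqref{eq:idempotent}, for
almost all $q'$ we have $r_N(P+q(q'S))<|S|\,r_N(P)$ for almost all $q$. Thus
$q'S$ is dependent in $\Lambda$ for almost all $q'$, and so $S$ is dependent in
$\omega\Lambda=J$. This shows that the rows indexed by an independent set of
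$J$ are skew.

Finally, let $P$ and $S$ be any finite sets, and let $S_0$ be a basis of $J|S$.
Then $P\times S_0$ spans $P\times S$ in $\widetilde N$, and it has rank
$r_N(P)\,|S_0|$.
\end{proof}

\section{Coordinates for tropical ideals}\label{s:coordinates}

In this section we construct fields and classical ideals from the product rule.
Throughout, $I\subseteq\Rbar\lx$ is a tropical ideal with underlying matroid
$N$, and $(N,J)$ satisfies the product rule.

\subsection{Valued division rings}

We allow valuations with values in a divisible ordered abelian group $\Gamma$
containing $\RR$.

\begin{definition}(\emph{Representations.})
A \emph{representation} of a loopless valuated matroid on $E$ consists of a
division ring $D$ with a valuation $\nu\colon D^*\to\Gamma$, vectors
$(v_t)_{t\in E}$ in a left $D$-vector space that represent the underlying
matroid, and elements $\eta_t\in\Gamma$, subject to the following condition.
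If $\sum_{t\in C}a_tv_t=0$ is a nontrivial relation on a circuit $C$, then
$(\nu(a_t)+\eta_t)_{t\in C}$ is the valuated circuit on $C$, up to an additive
constant in $\Gamma$.
\end{definition}

A representation of the restriction to one element $t'$ of each parallel class
extends to all of $E$. Indeed, if $t$ is parallel to $t'$ and $\alpha$ is the
valuated circuit on $\{t,t'\}$, put $v_t=v_{t'}$ and
$\eta_t=\eta_{t'}+\alpha_t-\alpha_{t'}$. The condition for the new circuits
follows by eliminating $t'$. In particular, loopless valuated matroids of rank
one have representations.

The next lemma is a form of the correspondence between valuations of projective
geometries and of their coordinate fields, which goes back to Dress and Wenzel
\cite{DW}. We include a proof.

\begin{lemma}\label{l:projective}
Let $V$ be a left vector space of finite dimension at least four over a
division ring $D$. Every valuated matroid whose underlying matroid is the
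projective space of $V$ has a representation with $\Gamma=\RR$.
\end{lemma}

\begin{proof}
For independent $u,v\in V$, let $\alpha$ be the valuated circuit on
$\{[u],[v],[u+v]\}$, and put $\delta(u,v)=\alpha_{[u]}-\alpha_{[v]}$. Suppose
that $v_1+\dots+v_c=0$ is a relation on a circuit with valuated circuit
$\beta$. Then
\begin{equation}\label{eq:delta}
\beta_{[v_i]}-\beta_{[v_j]}=\delta(v_i,v_j)\qquad\text{for } i\neq j .
\end{equation}
For $c=3$ this is the definition. For $c>3$ it follows by eliminating
$[v_i+v_j]$ from the two circuits that it forms with $[v_i],[v_j]$ and with the
remaining points. Taking $c=4$ gives $\delta(u,v)+\delta(v,z)=\delta(u,z)$ for
independent $u,v,z$.

For any nonzero $u,v$, consider $\delta(u,z)-\delta(v,z)$ with $z$ outside the
span of $u$ and $v$. It does not change if $z$ is replaced by a vector outside
the span of $u,v,z$. As $\dim V\geq4$, any two choices of $z$ can be compared
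with a third, so this number is independent of $z$. Fix $v_0\ne0$, and let
$\|u\|$ be the number attached to $(u,v_0)$. Choosing $z$ outside the span of
$u,v,v_0$ shows that $\delta(u,v)=\|u\|-\|v\|$. By \eqref{eq:delta}, the
valuated circuit of a relation $\sum v_i=0$ on a circuit is $(\|v_i\|)_i$.

We have $\delta(au,av)=\delta(u,v)$ for $a\in D^*$, so $\nu(a):=\|av\|-\|v\|$
does not depend on $v$. It is a homomorphism $D^*\to\RR$, and so $\nu(-1)=0$.
Suppose that $a$, $b$ and $a+b$ are nonzero, and take independent $u,v$.
Eliminate $[u]$ from the valuated circuits of the relations
\[ u+av-(u+av)=0\qquad\text{and}\qquad u-bv-(u-bv)=0 . \]
The result has entries $\|u+av\|$ and $\|u-bv\|$ at the corresponding points,
and an entry of at least $\min(\nu(a),\nu(b))+\|v\|$ at $[v]$. It must be the
valuated circuit of $(u+av)-(u-bv)-(a+b)v=0$. Hence
$\nu(a+b)\geq\min(\nu(a),\nu(b))$, and $\nu$ is a valuation. To finish, choose
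a vector $v_t$ for each point $t$ and put $\eta_t=\|v_t\|$.
\end{proof}

\begin{proposition}\label{p:skew}
There is a subgroup $L\subseteq\ZZ^n$ such that $N|L$ is connected, the
restriction of $I$ to $L$ has a representation, and every circuit $C$ of $J$
containing $0$ satisfies $qC\subseteq L$ for almost all $q$.
\end{proposition}

\begin{proof}
If all circuits of $J$ have two elements, let $L$ be the parallel class of $0$
in $N$. Otherwise let $L$ be the connected component of $0$ in $N$. In both
cases $L$ is a subgroup by translation invariance, and the last assertion holds
because $qC$ is a circuit of $N$ for almost all $q$. In the first case $L$ has
rank one, so we are done. Assume then that $J$ has a circuit
$C=\{u_1,\dots,u_c\}$ with $c\geq3$ and $0\in C$. For finite $P\subseteq L$ and
almost all $q$, the set $P+qC\subseteq L$ has rank $(c-1)r_N(P)$. Thus $L$ has
infinite rank.

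Let $\mathcal A$ be the class of valuated matroids isomorphic to a minor of the
restriction of $I$ to a finite subset of $L$. We first claim that for every
$A\in\mathcal A$, with ground set $E$, there is $A'\in\mathcal A$ on three
copies $E_1,E_2,E_3$ of $E$ such that
\begin{itemize}
\item each $E_i$ carries a copy of $A$, and any two of the $E_i$ are skew;
\item for $x\in E$, each of $x_1,x_2,x_3$ is in the closure of the other two.
\end{itemize}
Suppose that $A$ is obtained by restricting to $P=E\sqcup B$ and contracting
$B$. For almost all $q$, any $c-1$ of the sets $P+qu_i$ are skew, and $x+qC$ is
a circuit for each $x\in P$. For such a $q$, restrict $I$ to $P+qC$, and
contract $B+qu_i$ for $i\leq3$ and $P+qu_i$ for $i\geq4$. The remaining sets
$E_i=E+qu_i$ have the second property. For the first, note that $B+qu_3$ lies
in the closure of the other contracted elements, so it may be ignored, and that
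the sets $P+qu_i$ with $i\neq3$ are skew. Hence $E_1\cup E_2$ carries the
direct sum of two copies of $A$. The other pairs are symmetric, and the claim
follows.

Next suppose that $x,y\in E$ and $Y\subseteq E$ satisfy $x\notin\cl(y)$,
$y\notin\cl(Y)$ and $x\in\cl(Y\cup\{y\})$. We claim that $A$ has an extension
in $\mathcal A$ by one nonloop element lying in $\cl(Y)\cap\cl(\{x,y\})$. In
$A'$ contract $F=Y_3\cup\{y_2\}$ and restrict to $E_1\cup\{x_2\}$. We have
\[
r(E_1\cup F)=r(E_1\cup Y_2\cup\{y_2\})=r(E_1)+r(Y)+1=r(E_1)+r(F),
\]
so $F$ is skew to $E_1$, which therefore still carries $A$. The element $x_2$
is not a loop, because $E_2$ and $E_3$ are skew and $x\notin\cl(y)$. In $A'$ we
have $x_2\in\cl(Y_2\cup\{y_2\})\subseteq\cl(Y_1\cup F)$. Finally, the closure
of $\{x_1,y_1\}\cup F$ contains $y_3$, hence $x_3$, and hence $x_2$. This
proves the second claim.

Start with a finite connected subset $P\subseteq L$ of rank at least four.
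Apply the second claim countably many times, treating every triple $(x,y,Y)$
that arises. The union is a connected loopless valuated matroid that extends
the one on $P$ and has the same rank. In it, every flat meets every line with
which it spans a flat of rank one higher, unless the flat is empty. Its lattice
of flats is therefore modular. By the theorems of Birkhoff and Veblen--Young, a
connected simple modular matroid of finite rank at least four is the projective
space of a vector space over a division ring; see \cite{Birkhoff} or
\cite[\S3]{BGILPS}. By Lemma~\ref{l:projective}, the restriction of $I$ to $P$
has a representation.

Finally, $L$ is an increasing union of such sets $P$. The ultraproduct of their
representations along a nonprincipal ultrafilter is a representation on $L$,
with $\Gamma$ an ultrapower of $\RR$.
\end{proof}

\subsection{Commuting operators}

The division ring just constructed might not be commutative, and translations
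need not act linearly on the representation. Dilated circuits remove both
difficulties.

\begin{theorem}\label{t:operators}
For every $q\in Q$ there are a field $k_q$ with a valuation
$\val\colon k_q^*\to\Gamma$ and an ideal $\fa_q\subseteq k_q\lx$ such that the
following hold.
\begin{enumerate}
\item[(a)] If $f\in\fa_q$ then $q\supp(f)$ is a cycle of $N$.
\item[(b)] If $f=\sum a_ux^u\in\fa_q$ and $q\supp(f)$ is a circuit of $N$, then
$(\val(a_u))_u$ is the valuated circuit of $I$ on $q\supp(f)$, up to an
additive constant.
\item[(c)] Each circuit of $J$ is the support of an element of $\fa_q$ for
almost all $q$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $L$ and a representation $(D,\nu,v_t,\eta_t)$ as in
Proposition~\ref{p:skew}, and let $V$ be the span of the $v_t$. Let $G$ be the
set of pairs $(g,\lambda)$, where $\lambda\in L$ and $g\in\End_D(V)$ satisfies
\[ g(v_t)=c_t\,v_{t+\lambda}\quad\text{with } c_t\in D^*,
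\qquad\text{for all } t\in L. \]
Translation takes bases of $N|L$ to bases, so such a $g$ is invertible and $G$
is a group. Let $Z$ be its centre.

The map $g$ takes a relation on a circuit $C$ to a relation on $C+\lambda$.
Since $I$ is translation invariant, the element
\[ |g,\lambda|:=\nu(c_t)+\eta_{t+\lambda}-\eta_t \]
is the same for all $t\in C$. As $N|L$ is connected it does not depend on $t$
at all, and so it defines a homomorphism $G\to\Gamma$.

Let $k$ be the ring of all $a\in\End_D(V)$ that map each line $Dv_t$ into
itself and commute with $g$ for every $(g,\lambda)\in G$. Suppose that
$a(v_t)=0$ for some $t$. Applying $a$ to the relation on a circuit through $t$
gives a relation with smaller support, so $a$ vanishes on the whole circuit. By
connectivity $a=0$. Hence the nonzero elements of $k$ are those $a$ with
$(a,0)\in Z$, and $k$ is a field. The function $\val(a)=|a,0|$ is a valuation
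on $k$, because it equals $\nu(c_0)$ where $a(v_0)=c_0v_0$.

Fix $q$, and let $L_q$ be the group of $u\in\ZZ^n$ for which $Z$ contains a
pair $(g,qu)$. Since $Z$ is abelian and $L_q$ is free abelian, there is a
homomorphism $u\mapsto(\theta_u,qu)$ from $L_q$ to $Z$. Let $\mathfrak b$ be
the kernel of the ring homomorphism
\[ k[L_q]\to\End_D(V),\qquad \sum a_ux^u\mapsto\sum a_u\theta_u . \]
For $f=\sum a_ux^u\in\mathfrak b$, evaluation at $v_0$ gives a relation
$\sum d_uv_{qu}=0$ with support $q\supp(f)$, and
\begin{equation}\label{eq:weights}
\nu(d_u)+\eta_{qu}=\val(a_u)+|\theta_u,qu|+\eta_0 .
\end{equation}
Extend $u\mapsto|\theta_u,qu|$ to a homomorphism $\gamma\colon\ZZ^n\to\Gamma$.
Let $k_q=k(y_1,\dots,y_n)$, with the Gauss valuation for which
$\val(y^u)=\gamma(u)$. Let $\fa_q$ be generated by the polynomials
$\sum a_uy^ux^u$ with $\sum a_ux^u\in\mathfrak b$.

The matroid $M(\fa_q)$ is the direct sum, over the cosets of $L_q$, of copies
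of the matroid of $\mathfrak b$. Thus every element of $\fa_q$ of minimal
support is one of these generators, multiplied by a scalar and a monomial. This
proves (a). If $q\supp(f)$ is a circuit then $f$ has minimal support by (a), so
(b) follows from \eqref{eq:weights}.

To prove (c), let $C$ be a circuit of $J$. We may assume that $0\in C$, and we
put $C'=C\setminus\{0\}$. Let $P\subseteq L$ be a finite set containing the
circuits given by Lemma~\ref{l:generation} for $N|L$. The relations among the
$v_t$ are then spanned by those supported in translates of $P$. For almost all
$q$, the set $qC$ is a circuit of $N|L$ and the sets $P+qu$ with $u\in C'$ are
skew. Fix such a $q$. For each $t\in L$ there is a unique expression
\[ v_t=\sum_{u\in C'}c_u(t)\,v_{t+qu},\qquad c_u(t)\in D^* . \]

We claim that $T_u(v_t):=c_u(t)v_{t+qu}$ defines a linear map on $V$ for each
$u\in C'$. If $\sum_t b_tv_t=0$ is a relation supported in $P+t_0$, then
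\[ \sum_{u\in C'}\Bigl(\sum_t b_t\,c_u(t)\,v_{t+qu}\Bigr)=0 . \]
The inner sums lie in the spans of the skew sets $P+t_0+qu$, so each of them is
zero. This proves the claim. Thus $(T_u,qu)\in G$, and $\sum_{u\in C'}T_u$ is
the identity.

For any $(g,\lambda)\in G$ and $t\in L$ we now have
\[ \sum_{u\in C'}gT_u(v_t)=g(v_t)=\sum_{u\in C'}T_ug(v_t). \]
On both sides the term indexed by $u$ lies on the line $Dv_{t+\lambda+qu}$, and
these lines are independent. Hence $gT_u=T_ug$, so $(T_u,qu)\in Z$. It follows
that $u\in L_q$ and $T_u=a_u\theta_u$ for some $a_u\in k^*$. The polynomial
$1-\sum_{u\in C'}a_ux^u$ lies in $\mathfrak b$ and has support $C$.
\end{proof}

\section{Realizability of tropical ideals}\label{s:realizability}

In this section we prove the results stated in the introduction. So far we have
not identified the characteristic of the fields we constructed. It is
determined by the following lemma.

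\begin{lemma}\label{l:characteristic}
Let $M$ be an $m$-closed invariant matroid, and let $Y$ be an irreducible
variety of dimension $d$ over $k$ with $M\preceq M(Y)$. Suppose that $V(M)$ has
local dimension $d$ at some point $w\in\trop(Y)$. Then $m$ is a power of the
characteristic of $k$, or $Y$ is a coset of a subtorus.
\end{lemma}

\begin{proof}
Write $[q]$ for the $q$th power map of the torus, and measure degrees in
$\mathbb P^n$. Let $C_1,\dots,C_l\subseteq\NN^n$ be circuits of $M$ that cut
out $V(M)$. For $q\in Q$ the set $qC_i$ is a cycle of $M(Y)$, so there is a
polynomial $g_i$ with support $C_i$ that vanishes on $[q]Y$. Let $Y'$ be an
irreducible component, containing $[q]Y$, of the zero set of $g_1,\dots,g_l$ in
the torus. Then
\[ w\in\trop(Y)=\trop([q]Y)\subseteq\trop(Y')\subseteq V(M). \]
As $\trop(Y')$ is pure, $\dim Y'\leq d$ and so $Y'=[q]Y$. By B\'ezout's
inequality \cite[Example 8.3.1]{Fulton} we get $\deg[q]Y\leq\prod\deg g_i$.
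This bound does not depend on $q$.

Let $m'$ be the largest divisor of $m$ that is invertible in $k$, and suppose
that $m'>1$. If $k$ has characteristic $\ell>0$, then $[\ell]$ acts on points
by a field automorphism, so it preserves degrees. Hence $\deg[q']Y$ is bounded
as $q'$ runs over the powers of $m'$. The map $[q']$ is \'etale, and its degree
on $Y$ is the number of $q'$-torsion points in the stabilizer $\Stab(Y)$. This
number is $O((q')^{\dim\Stab(Y)})$. The projection formula gives
\[ (q')^d\deg Y=\deg([q']|_Y)\cdot\deg[q']Y=O\bigl((q')^{\dim\Stab(Y)}\bigr). \]
Thus $\dim\Stab(Y)\geq d$, and $Y$ is a coset of a subtorus.
\end{proof}

\begin{theorem}\label{t:varieties}
(Varieties of Frobenius-closed ideals are realizable.)
Let $M$ be an $m$-closed invariant matroid on $\ZZ^n$. There are finitely many
irreducible varieties $Y_i$ with $M\preceq M(Y_i)$ and
$V(M)=\bigcup_i\trop(Y_i)$. If $m$ is a power of a prime $p$, they can be taken
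over a single field of characteristic $p$. Otherwise they can be taken to be
subtori.
\end{theorem}

\begin{proof}
Fix a rational fan structure on $V(M)$, and let $\sigma$ be a maximal cone, of
dimension $d$. Choose a point $w$ in the relative interior of $\sigma$ that
lies in no rational subspace of dimension less than $d$. Take $J$ and $N$ from
Theorem~\ref{t:product}. Apply Theorem~\ref{t:operators} to the tropical ideal
in $\Rbar\lx$ generated by the Boolean ideal of $N$.

Let $k$ be the ultraproduct of the fields $k_q$ along $\omega$. Let
$\fa\subseteq k\lx$ be the ideal of those polynomials whose $q$th component
lies in $\fa_q$ for almost all $q$. By part (a) of Theorem~\ref{t:operators},
the support of any element of $\fa$ is a cycle of $J$. By part (c), every
circuit of $J$ is such a support. Hence $M(\fa)=J$.

Since $w\in V(J)$, the zero set of $\fa$ over the algebraic closure of $k$ has
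an irreducible component $Y$ with $w\in\trop(Y)$. We have
$M\preceq J\preceq M(Y)$, and so $\trop(Y)\subseteq V(M)$. Near $w$ the set
$\trop(Y)$ is contained in $\sigma$, which gives $\dim Y\leq d$. The choice of
$w$ gives $\dim Y\geq d$. By the balancing condition, the weight of $\trop(Y)$
is constant along the relative interior of $\sigma$. Therefore
$\sigma\subseteq\trop(Y)$. Doing this for each maximal cone gives the
varieties $Y_i$.

By Lemma~\ref{l:characteristic}, each $Y_i$ is a coset of a subtorus unless $m$
is a power of the characteristic of its field. A coset has the same matroid as
the corresponding subtorus over any field. Finally, finitely many fields of
characteristic $p$ embed in a common algebraically closed field.
\end{proof}

Since tropicalizations in characteristic $p$ are $p$-closed, this proves
Theorems~\ref{t:introvarieties} and~\ref{t:introcomposite}.

\begin{theorem}\label{t:ideals}
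(Realizability of tropical ideals.)
An invariant matroid is $p$-irreducible if and only if it equals $M(X)$ for an
irreducible variety $X$ in characteristic $p$. More generally, a tropical ideal
$I\subseteq\Rbar\lx$ is $p$-irreducible if and only if it is the
tropicalization of a prime ideal over an algebraically closed field of
characteristic $p$ with a real valuation.
\end{theorem}

\begin{proof}
Let $M$ be $p$-closed with $V(M)\neq\emptyset$. By Theorem~\ref{t:varieties}
there is an irreducible variety $Y$ in characteristic $p$ with $M\preceq M(Y)$
and $\dim Y=\dim V(M)$. If $M$ is $p$-irreducible, this forces $M=M(Y)$.
Conversely, if $M(X)\preceq M$ and $\dim X=\dim V(M)$, then
Lemma~\ref{l:maximal} gives $M(X)=M=M(Y)$. So $M(X)$ is $p$-irreducible. This
proves the first statement, and the ``if'' direction of the second.

Now let $I$ be $p$-irreducible, with underlying matroid $M$. By the first
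statement and Lemma~\ref{l:classical}, the pair $(M,M)$ satisfies the product
rule for $m=p$, and multiplication by any $q\in Q$ preserves ranks in $M$.
Apply Theorem~\ref{t:operators}, and choose $q$ such that (c) holds for the
finitely many circuits given by Lemma~\ref{l:generation} for $M$. That lemma
and (a) show that $M(\fa_q)=M$. Since $I$ is $p$-closed, its valuated circuit
on $qC$ is $q$ times its valuated circuit on $C$. Divide the valuation of $k_q$
by $q$. By (b), the valuations of the coefficients of any polynomial of minimal
support in $\fa_q$ then form a valuated circuit of $I$, up to a constant.

We next pass to a real valuation. Let $\mathcal O\subseteq k_q$ be the
valuation ring of elements whose valuation is bounded below by a real number.
Taking standard parts gives a real valuation on its residue field $k$. Scale
each polynomial of minimal support in $\fa_q$ so that one coefficient is $1$.
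Its nonzero coefficients then have real valuations, so they are units of
$\mathcal O$. Let $\fa\subseteq k\lx$ be the span of the reductions of these
polynomials, which is an ideal.

Fix a finite set $P$ and a basis of $M|P$. Every scaled polynomial supported in
$P$ is an $\mathcal O$-linear combination of those for the fundamental
circuits, as one sees from the coefficients outside the basis. The reductions
of the scaled polynomials supported in $P$ therefore span a space of dimension
$|P|-r_M(P)$. This space defines a quotient of $M|P$ of the same rank, which
must be $M|P$. It follows that $M(\fa)=M$. The valuated circuits agree too, so
$\trop(\fa)=I$.

Extend the valuation to the algebraic closure of $k$, which does not change
$\trop(\fa)$. Let $Y$ be an irreducible component of maximal dimension of the
zero set of $\fa$. Then $M\preceq M(Y)$ and $\dim Y=\dim V(M)$. By
Lemma~\ref{l:characteristic}, either $k$ has characteristic $p$ or $Y$ is a
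coset of a subtorus. In both cases $M(Y)$ is $p$-closed, so $M(Y)=M$. Comparing
dimensions on each finite set of monomials shows that $\fa$ generates the prime
ideal of $Y$. If $Y$ is a coset, then $I$ depends only on the subtorus and on
the valuation of one point of $Y$. We can then realize $I$ over any
algebraically closed field of characteristic $p$ with value group $\RR$.
\end{proof}

\begin{remark}
Theorem~\ref{t:varieties} is about Boolean coefficients. For a $p$-closed ideal
$I\subseteq\Rbar\lx$ it applies to $\varphi(I)$ and to all initial ideals of
$I$, as these are again $p$-closed. We have not proved that $V(I)$ itself is a
tropicalization when $I$ has real coefficients and is not $p$-irreducible.
\end{remark}

We finish with the two applications. A sequence of matroids on $\ZZ^n$
\emph{converges} to $M$ if on each finite set its terms eventually agree with
$M$.

\begin{corollary}\label{c:zero}
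(Characteristic zero.)
An invariant matroid equals $M(X)$ for an irreducible variety $X$ in
characteristic zero if and only if it is the limit of $p_j$-irreducible
invariant matroids for some primes $p_j\to\infty$.
\end{corollary}

\begin{proof}
Suppose that $M$ is such a limit. By Theorem~\ref{t:ideals} the terms of the
sequence are $M(X_j)$, for irreducible varieties $X_j$ over fields $k_j$ of
characteristic $p_j$. A nonprincipal ultraproduct $k$ of the $k_j$ is
algebraically closed of characteristic zero. The kernel of the map from $k\lx$
to the ultraproduct of the domains $k_j[X_j]$ is a prime ideal with matroid
$M$.

Conversely, let $X$ be given. Take a monic Gr\"obner basis for its closure in
affine space, and let $A$ be the ring generated by the coefficients. This basis
remains a Gr\"obner basis on every fibre over $\operatorname{Spec}A$, so normal
forms of monomials specialize. Fix a finite set $P$, which we may translate
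into $\NN^n$. Over a nonempty open subset of $\operatorname{Spec}A$ the fibres
are geometrically integral \cite[9.7.7]{EGA}, meet the torus, and have the same
matroid on $P$ as $X$. This open set has points of every sufficiently large
characteristic. Now let $P$ grow and apply Theorem~\ref{t:ideals}.
\end{proof}

\begin{corollary}\label{c:algebraic}
(Algebraic matroids.)
A matroid on $\{1,\dots,n\}$ is algebraic over a field of characteristic $p$ if
and only if there is a $p$-irreducible invariant matroid $M$ on $\ZZ^n$ with
the following property: a set $T\subseteq\{1,\dots,n\}$ is independent exactly
when the coordinate sublattice $\ZZ^T$ is independent in $M$.
\end{corollary}

\begin{proof}
In an algebraic representation we may assume that the ground field is
algebraically closed and that the $n$ elements are nonzero. They are then the
coordinate functions on an irreducible variety $X$, and every $X$ arises in
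this way. The coordinates indexed by $T$ are algebraically independent exactly
when the Laurent monomials in them are linearly independent. The result follows
from Theorem~\ref{t:ideals}.
\end{proof}

\end{document}
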